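\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{{\rm id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

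\title{Central Limit Theorems for Coulomb Gases of Real Ginibre Type at Every Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider planar Coulomb gases made of real points and complex conjugate pairs, in a general external potential and at an arbitrary temperature. The basic example is the spectrum of a real Ginibre matrix. We prove a Central Limit Theorem for smooth linear statistics, with explicit mean and variance. The test function may cross the real axis and, when the droplet is connected and regular, also the edge of the droplet. This extends to the real symmetry class the theorems of Ameur, Hedenmalm and Makarov, of Lebl\'e and Serfaty, and of Bauerschmidt, Bourgade, Nikula and Yau. The proof needs neither correlation kernels nor an expansion of the free energy. It shows directly that the gas carries no shear stress, by letting it slide along the boundaries of small ellipses. We apply the results to non-Gaussian real matrix models and to the plasma at a Neumann wall.
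\end{abstract}

\section{Introduction}

The eigenvalues of a complex Gaussian matrix form a Coulomb gas in the plane, and the fluctuations of such gases around their equilibrium are by now well understood. The eigenvalues of a real Gaussian matrix form a Coulomb gas of a different kind. A random number of them lie on the real axis, and each of the others is tied to its mirror image (see \cite{BF} for a survey). The subject of this paper is the fluctuation theory of gases of the second kind.

Let $\HH$ be the upper half-plane. A \emph{configuration of size $n$} consists of $k$ real points $x_1,\dots,x_k$, of $m$ points $w_1,\dots,w_m\in\HH$ and of the conjugates $\bar w_1,\dots,\bar w_m$, where $k+2m=n$. We list all these points as $z_1,\dots,z_n$. Given $\beta>0$, a potential $Q$, a number $a\ge0$ and a positive function $b$, let $\PP_n$ be the probability measure on configurations of size $n$, with $k$ and $m$ allowed to vary, that is proportional to
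\begin{equation}\label{eq:model}
\prod_{i<j}|z_i-z_j|^{\beta/2}\prod_{i=1}^n\e^{-\frac{\beta n}4Q(z_i)}\
\frac{a^k}{k!\,m!}\prod_{i=1}^k{\rm d}x_i\prod_{j=1}^m b(\sqrt n\im w_j)\dd A(w_j).
\end{equation}
Here ${\rm d}A$ is Lebesgue measure. By the formula of Lehmann and Sommers \cite{LeS} and Edelman \cite{Ed}, the real Ginibre ensemble is the case $Q(z)=|z|^2$ and
\begin{equation}\label{eq:ginoe}
\beta=2,\qquad a=1,\qquad b(y)=2\e^{2y^2}\operatorname{erfc}(\sqrt2\,y).
\end{equation}
For $\beta=2$ and general weights, \eqref{eq:model} is a Pfaffian process \cite{BS}. The choice $a=0$ gives the one-component plasma with image charges \cite{F,KS}, which contains the planar symplectic ensembles.

As $n\to\infty$ the points distribute according to an equilibrium measure $\sigma$, whose support $S$ is called the droplet. We are interested in the fluctuations
$$
X_f^{(n)}=\sum_{i=1}^nf(z_i)-n\int f\dd\sigma
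$$
for smooth $f$. For the ordinary Coulomb gas, with density proportional to $\prod_{i<j}|z_i-z_j|^\beta\prod_i\e^{-\beta nQ(z_i)/2}$ and a connected regular droplet, it is known that
\begin{equation}\label{eq:known}
X_f^{(n)}-\EE X_f^{(n)}\to N\Big(0,\frac1{2\pi\beta}\int_\C|\nabla f^S|^2\dd A\Big)
\end{equation}
in distribution, where $f^S$ is the bounded harmonic extension of $f|_S$. Rider and Vir\'ag \cite{RV} proved this for the complex Ginibre ensemble. Ameur, Hedenmalm and Makarov \cite{AHM} treated $\beta=2$ and analytic $Q$. The case of general $\beta$ is due to Lebl\'e and Serfaty \cite{LS} and, for test functions in the bulk, to Bauerschmidt, Bourgade, Nikula and Yau \cite{BBNY}.

In the real class, the available theorems concern matrices with independent entries or pairs of entries. Kopel \cite{Ko} treated the real Ginibre ensemble for $f$ supported away from the axis and the edge. Cipolloni, Erd\H os and Schr\"oder \cite{CES} removed both restrictions and allowed general real i.i.d.\ entries. O'Rourke and Renfrew \cite{OR} treated real elliptic matrices and analytic $f$. Within the family \eqref{eq:model}, these results cover only $\beta=2$ and quadratic $Q$. For $a=0$, $\beta=2$ and radial $Q$, radial statistics can be computed from skew-orthogonal polynomials \cite{ABES,BKS}. We know of no analogue of \eqref{eq:known} for a general potential in the presence of real points, nor of one for $\beta\ne2$. We prove such a theorem for the whole family \eqref{eq:model}.

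As in \cite{J,AHM,LS,BBNY}, we start from a change of variables. In two dimensions this produces a singular quadratic statistic, called the anisotropy in \cite{LS}, which is a priori as large as the main term. Physically it is the shear stress of the gas, and the main task is to show that it vanishes. In \cite{AHM} this is done by approximating the correlation kernel, and in \cite{LS,BBNY} by expanding the free energy up to $o(n)$. For \eqref{eq:model}, the real points and the singular behavior of $b$ at the axis complicate both routes.

Our argument is different. Inside a small ellipse we move the particles by a flow that preserves $\sigma$, and outside we leave them where they are. Although this map is discontinuous, the discontinuity costs only $o(n)$ in energy for most positions of the ellipse. A shear stress in the ellipse would therefore allow us to lower the energy by a multiple of $n$, and so it is exponentially unlikely. We fill most of the droplet with such ellipses. The remaining region contains the real axis and the edge, and a resampling argument shows that it holds little energy. In this way we need no information about the local structure of the gas near the axis.

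\section{Statement of results}

\subsection{The Central Limit Theorem}

Throughout, $\beta>0$ is fixed, $z=x+\ii y$, and $\Delta=\partial_x^2+\partial_y^2$. We make two standing assumptions.

\begin{itemize}
\item[(A1)] The function $b$ is positive and $C^1$ on $(0,\infty)$ and integrable at $0$. The function $\kappa(y)=yb'(y)/b(y)$ is bounded and has a limit $\alpha$ as $y\to\infty$. If $a=0$, then $n$ is even.
\item[(A2)] The function $Q:\C\to(-\infty,\infty]$ is lower semicontinuous and finite on some open set, $Q(\bar z)=Q(z)$, and $\liminf_{z\to\infty}Q(z)/\log|z|>2$. Let $\sigma$ be the probability measure minimizing
$$\iint\log\frac1{|z-w|}\dd\sigma(z)\dd\sigma(w)+\int Q\dd\sigma,$$
and let $S$ be its support. Then $Q$ is $C^\infty$ in an open set $\cO\supset S$, $\Delta Q>0$ on $S$, $\partial S$ has zero area, and the interior $S^\circ$ meets $\R$.
\end{itemize}

Write $g(z)=-\log|z|$. We recall from \cite{HM,ST} that ${\rm d}\sigma=\varrho\,1_S\dd A$ with $\varrho=\Delta Q/4\pi$. Moreover, for a suitable constant, the effective potential
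$$W=Q+2g*\sigma-\text{const}$$
vanishes on $S$ and is nonnegative outside a set of capacity zero. Such a set almost surely contains no particle. The function $W$ is $C^1$ in $\cO$, and $\nabla W=0$ on $S$.

We call $Q$ \emph{regular} if $S$ is the closure of a connected domain with $C^\infty$ boundary and $W>0$ on $\C\setminus S$. The domain may have holes. In the regular case, $\phi^S$ denotes the function equal to $\phi$ on $S$ and to the Poisson integral of $\phi|_{\partial S}$ on $(\C\cup\{\infty\})\setminus S$. This makes sense also for $\phi=\log|y|$, since by symmetry $\partial S$ meets $\R$ at right angles.

Replacing $f$ by $\frac12(f(z)+f(\bar z))$ does not change $X_f^{(n)}$, so we only need to consider symmetric $f$. Here is our main result.

\begin{theorem}\label{th:main}
Let $f\in C_c^\infty(\C)$ be real-valued with $f(\bar z)=f(z)$. Suppose that either
\begin{itemize}
\item[\rm(i)] $f$ is supported in $S^\circ$, or
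\item[\rm(ii)] $Q$ is regular.
\end{itemize}
Then for every $t\in\R$,
$$\lim_{n\to\infty}\EE\exp\big(tX_f^{(n)}\big)=\exp\big(t\,\mathfrak m(f)+\tfrac12t^2\,\mathfrak v(f)\big),$$
where
\begin{align}
\mathfrak v(f)&=\frac1{\pi\beta}\int_\C|\nabla f^S|^2\dd A,\label{eq:var}\\
\mathfrak m(f)&=\frac1{4\pi}\int_\C\Delta f\,\Big[\Big(\frac2\beta-\frac12\Big)\big(1_S+(\log\Delta Q)^S\big)-\frac{2\alpha}\beta(\log|y|)^S\Big]\dd A.\label{eq:mean}
\end{align}
In case {\rm(i)} the superscripts $S$ are to be omitted. In particular, $X_f^{(n)}\to N(\mathfrak m(f),\mathfrak v(f))$ in distribution and in the sense of moments.
\end{theorem}

\begin{remark}
The variance does not depend on $a$ or $b$, and the mean depends on them only through $\alpha$. In particular, the limit does not detect whether real points are present.
\end{remark}

\begin{remark}
In case (i) the droplet may be disconnected and may have a singular boundary. We have not tried to minimize the smoothness of $f$ and $Q$. The proof gives no rate of convergence, and we do not treat mesoscopic test functions.
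\end{remark}

The weight \eqref{eq:ginoe} satisfies (A1) with $\alpha=-1$. We state this case on its own.

\begin{corollary}\label{cor:real}
Assume \eqref{eq:ginoe}, and let $f$ and $Q$ be as in Theorem \ref{th:main}. Then
$$X_f^{(n)}\to N\Big(\frac1{8\pi}\int\Delta f\,\big[1_S+(\log(y^2\Delta Q))^S\big]\dd A,\ \frac1{2\pi}\int|\nabla f^S|^2\dd A\Big).$$
\end{corollary}

Theorem \ref{th:main} also says that, inside the droplet, the logarithm of the modulus of the characteristic polynomial converges to the Gaussian Free Field on $\HH$ with Neumann boundary conditions.

\begin{corollary}\label{cor:gff}
Let $Q$ be regular and $L_n(z)=\sum_i\log|z-z_i|-n\int\log|z-w|\dd\sigma(w)$. For real $\phi\in C_c^\infty(S^\circ)$ with $\int\phi\dd A=0$, the variable $\int\phi L_n\dd A$ converges in distribution to a Gaussian with variance
$$\frac1\beta\iint\log\frac1{|z-w||z-\bar w|}\,\phi(z)\phi(w)\dd A(z)\dd A(w).$$
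\end{corollary}

\begin{proof}
Let $\phi_s$ be the symmetrization of $\phi$ and $f=-g*\phi_s$. Then $\int\phi L_n\dd A=X_f^{(n)}$, $f^S=f$, and $\int|\nabla f|^2\dd A=2\pi\int\phi_s\,(g*\phi_s)\dd A$. By Corollary \ref{cor:apriori} below, all points lie in a fixed disc with probability tending to one. We may therefore cut off $f$ outside a larger disc and apply Theorem \ref{th:main}.
\end{proof}

\subsection{Absence of shear stress}

Let
$$\mu=\sum_{i=1}^n\delta_{z_i},\qquad \nu=\mu-n\sigma.$$
We write $\rho(\phi)=\int\phi\dd\rho$, so that $X_f^{(n)}=\nu(f)$. Vector fields are identified with complex functions. For a Lipschitz field $\psi$ and a signed measure $\rho$, put
$$[\psi](z,w)=\frac{\psi(z)-\psi(w)}{z-w},\qquad A_\psi(\rho)=-\re\iint_{z\ne w}[\psi]\dd\rho\dd\rho.$$
This is the derivative of the logarithmic energy of $\rho$ along $\psi$.

We call $\psi$ \emph{admissible} if $\psi(\bar z)=\overline{\psi(z)}$ and one of the following holds: either $\psi\in C_c^\infty(S^\circ)$; or $Q$ is regular and $\psi$ is continuous, compactly supported in $\cO$, and $C^\infty$ up to the boundary on each side of $\partial S$. The heart of the proof of Theorem \ref{th:main} is the next result.

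\begin{theorem}\label{th:stress}
For every admissible $\psi$,
$$\frac1nA_\psi(\nu)\to\frac12\int\dv\psi\dd\sigma\qquad\text{and}\qquad\mu(W)\to0$$
in probability as $n\to\infty$.
\end{theorem}

The point is that the shear $\bar\partial\psi$ does not appear in the limit.

\subsection{Overview of the rest of the paper}

Section 3 collects deterministic facts about Sobolev spaces, the Coulomb energy and the change of variables. Section 4 contains the probabilistic estimates, including the lemma on cutting the gas along ellipses. Theorems \ref{th:stress} and \ref{th:main} are proved in Section 5, and Section 6 discusses examples.

\section{Preliminaries}

From now on $n$ is large and $\gamma=\beta/4$. Constants $C$ do not depend on $n$ or on the configuration. We write $\rho_B$ for the restriction of a measure $\rho$ to a set $B$, and a star denotes the mirror image in $\R$.

\subsection{Preliminaries from the theory of Sobolev spaces}

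Let $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$ and let $\|T\|_s^2=\int|\hat T(\xi)|^2\langle\xi\rangle^{2s}\dd\xi$ define the norm of $H^s=H^s(\R^2)$. The Cauchy transform $\cC T=\frac1z*T$ satisfies $\bar\partial\,\cC T=\pi T$. We use the following standard facts (see \cite{LM} for the last three).
\begin{enumerate}
\item If $\chi\in C_c^\infty$ and $T$ is supported in a fixed disc, then
\begin{equation}\label{eq:elliptic}
\|\chi\,\cC T\|_{s+1}+\|\chi\,(g*T)\|_{s+2}\le C\|T\|_s.
\end{equation}
\item Multiplication by the indicator function of a bounded domain with smooth boundary is bounded on $H^s$ for $|s|<1/2$.
\item On distributions supported in a fixed compact set, push-forward by a smooth diffeomorphism is bounded in every $H^s$.
\item We have $H^{1/4}\subset L^{8/3}$, and functions in $H^{5/4}$ are continuous. If $E$ is an ellipse, $h\in L^2(E)$ and $\nabla h\in H^{1/4}(E)$, then $h$ has an extension in $H^{5/4}$, with a corresponding bound on the norm.
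\end{enumerate}

\subsection{Preliminaries on the Coulomb energy}

Put
$$I(\rho,\rho')=\iint_{z\ne w}g(z-w)\dd\rho(z)\dd\rho'(w),\qquad F(\rho)=I(\rho,\rho).$$
Then ${\rm d}\PP_n\propto\e^{-\gamma H}\dd\lambda_n$, where
\begin{equation}\label{eq:split}
H=F(\mu)+n\mu(Q)=F(\nu)+n\mu(W)+\text{const}
\end{equation}
and $\lambda_N$ is the measure on configurations of size $N$ given by
$${\rm d}\lambda_N=\frac{a_n^k}{k!\,m!}\prod_i{\rm d}x_i\prod_jb_n(\im w_j)\dd A(w_j),\qquad a_n=\frac a{b(\sqrt n)^{1/2}},\quad b_n(y)=\frac{b(\sqrt ny)}{b(\sqrt n)}.$$
By (A1), $b_n(y)\to y^\alpha$ locally uniformly on $(0,\infty)$, and
\begin{equation}\label{eq:weights}
|\log b_n(y)|\le C|\log y|,\qquad\int_0^1b_n\dd y\le n^C,\qquad|\log a_n|\le C\log n\ \text{ if }a>0.
\end{equation}

Let $M=\max_S\varrho$. Consider measures $\rho=\sum_{i=1}^N\delta_{\zeta_i}-n\tau$, where the points are distinct and $\tau\ge0$ has compact support and density at most $4M$. For these we define the renormalized energy
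$$G(\rho)=F(\rho)+\tfrac12N\log n+(8\pi M+1)N+\rho(\C)^2\log(10R).$$
The radius $R\ge1$ will be fixed in Corollary \ref{cor:apriori}. It plays no role when $\rho(\C)=0$. The next lemma is Onsager's classical smearing argument (cf.\ \cite{S}).

\begin{lemma}\label{lem:onsager}
If $\rho(\C)=0$, or if the support of $\rho$ has diameter at most $3R$, then $G(\rho)\ge N$. Moreover,
\begin{equation}\label{eq:sobolev}
\|\nu\|_{-s}^2\le C_s\,G(\nu)\qquad\text{for every }s>1.
\end{equation}
\end{lemma}

\begin{proof}
Let $\delta^\eta$ be the uniform probability measure on $|z|=\eta$, and $g_\eta=g*\delta^\eta*\delta^\eta$. Then $g_\eta\le g$, $g_\eta(0)=-\log\eta$ and $\int(g-g_\eta)\dd A=\pi\eta^2$. Hence
\begin{equation}\label{eq:smear}
F(\rho*\delta^\eta)=\iint g_\eta(z-w)\dd\rho\dd\rho\le F(\rho)-N\log\eta+8\pi MNn\eta^2.
\end{equation}
The kernel $g$ is positive definite on measures of total mass zero, and $g+\log(10R)$ is positive definite on all measures in a disc of radius $5R$. Taking $\eta=n^{-1/2}$ proves the first claim.

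For the second, note that
$$F(\nu*\delta^\eta)=\frac1{2\pi}\int|\hat\nu(\xi)|^2J_0(\eta|\xi|)^2|\xi|^{-2}\dd\xi,$$
where the Bessel function $J_0$ is at least $\frac12$ on $[0,1]$. For $T\ge1$ take $\eta=1/(T\sqrt n)$ in \eqref{eq:smear}. Since $G(\nu)\ge n$, we get $\int_{|\xi|\le T}|\hat\nu|^2|\xi|^{-2}\dd\xi\le C(1+\log T)G(\nu)$. Summing over dyadic $T$ gives \eqref{eq:sobolev}.
\end{proof}

Next we need a commutator estimate. Estimates of this type go back to \cite{LS}, and sharp versions of all orders are proved in \cite{RS}. In the plane there is a short proof, which also covers measures of nonzero mass.

\begin{lemma}\label{lem:comm}
Let $\rho=\nu_B$, where either $B=\C$ or $\rho$ is supported in $\{|z|\le R\}$. Let $v$ be Lipschitz on $B$ with constant $L$. Then $|A_v(\rho)|\le4LG(\rho)$. If $L\le\frac14$, then also
$$\big|F((\id+v)_*\rho)-F(\rho)-A_v(\rho)\big|\le16L^2G(\rho).$$
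\end{lemma}

\begin{proof}
For \emph{complex} $t$ with $|t|\le1/(2L)$, the map $\id+tv$ changes distances in $B$ by a factor between $\frac12$ and $\frac32$. So Lemma \ref{lem:onsager} applies to $(\id+tv)_*\rho$. Expanding $-\re\log(1+t[v])$, we find
$$0\le G((\id+tv)_*\rho)=G(\rho)+\re\sum_{l\ge1}c_lt^l,\qquad c_l=\frac{(-1)^l}l\iint_{z\ne w}[v]^l\dd\rho\dd\rho.$$
Carath\'eodory's inequality for nonnegative harmonic functions in a disc gives $|c_l|\le2(2L)^lG(\rho)$. Both claims follow, since $A_v(\rho)=\re c_1$.
\end{proof}

\subsection{The vector field attached to a test function}

For admissible $\psi$ define the bounded function
\begin{equation}\label{eq:Xi}
\Xi\psi(z)=\psi(z)\cdot\nabla W(z)-2\int\psi(w)\cdot\nabla g(z-w)\dd\sigma(w)
\end{equation}
and the number
$$q(\psi)=\re\iint[\psi]^2\dd\sigma\dd\sigma+\int\nabla^2Q(\psi,\psi)\dd\sigma.$$
We invert $\Xi$ in the same way as in \cite{LS}.

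\begin{lemma}\label{lem:field}
Let $f$ and $Q$ be as in Theorem \ref{th:main}. There is an admissible $\psi$ such that $f=\Xi\psi+\text{\rm const}+f_0$, where $f_0=0$ in case {\rm(i)} and $|f_0|\le CW$ in case {\rm(ii)}. Moreover,
\begin{equation}\label{eq:mv}
\mathfrak v(f)=\frac{q(\psi)}\gamma,\qquad\mathfrak m(f)=\Big(\frac1{2\gamma}-\frac12\Big)\int\dv\psi\dd\sigma+\frac\alpha{2\gamma}\int\frac{\im\psi}y\dd\sigma.
\end{equation}
\end{lemma}

\begin{proof}
Let $u=f^S$. We look for $\psi$ satisfying
\begin{equation}\label{eq:master}
4\pi\dv(\psi\sigma)=\Delta u\ \text{ as distributions},\qquad\psi\cdot\nabla W=f-u\ \text{ near }S.
\end{equation}
In case (i) take $\psi=\nabla f/\Delta Q$. Then the second equation holds everywhere.

In case (ii), let $\mathbf n$ be the outer normal and $d$ the distance to $S$. The functions $u$ and $g*\sigma$ are harmonic outside $S$ with smooth boundary values. Hence $u$ and $W$ are smooth up to $\partial S$ from the outside. In an outer collar we can therefore write $f-u=d\,\phi_0$ and $\nabla W=d\,\mathbf N$ with smooth $\phi_0$ and $\mathbf N$, and $\mathbf N=\Delta Q\,\mathbf n$ on $\partial S$. The outer normal derivative of $u$ has integral zero over $\partial S$, and $S^\circ$ is connected. So the Neumann problem $\Delta h=\Delta f$ in $S^\circ$, $\partial_{\mathbf n}h=\phi_0$ on $\partial S$, has a smooth solution. Set $\psi=\nabla h/\Delta Q$ on $S$. This gives the first equation in \eqref{eq:master}. Let $\tilde\psi$ be a smooth extension, and in the collar put
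$$\psi=\tilde\psi+(\phi_0-\tilde\psi\cdot\mathbf N)\,\mathbf N/|\mathbf N|^2.$$
The correction vanishes on $\partial S$, and the second equation holds. After cutting off and symmetrizing, $\psi$ is admissible.

By \eqref{eq:master}, the second term of \eqref{eq:Xi} equals $-\frac1{2\pi}g*\Delta u=u-u(\infty)$. Thus $f_0=f-u(\infty)-\Xi\psi$ vanishes in case (i). In case (ii) it is bounded and vanishes near $S$, which implies $|f_0|\le CW$.

For $\phi\in C_c^\infty(\C)$, \eqref{eq:master} and Green's formula give
\begin{equation}\label{eq:green}
4\pi\int\psi\cdot\nabla\phi\dd\sigma=\int\nabla f^S\cdot\nabla\phi^S\dd A=-\int\Delta f\,\phi^S\dd A.
\end{equation}
In $S^\circ$ we have $\Xi\psi=\psi\cdot\nabla Q+2\int(\psi(z)-\psi(w))\cdot\nabla g(z-w)\dd\sigma(w)$. Differentiating along $\psi$ and using $\nabla W=0$, we get
$$\psi\cdot\nabla f=\nabla^2Q(\psi,\psi)+2\int\nabla^2g(z-w)\big(\psi(z),\psi(z)-\psi(w)\big)\dd\sigma(w).$$
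Integrate against $\sigma$, symmetrize in $z$ and $w$, and use $\nabla^2g(z)(v,v)=\re(v/z)^2$. This yields $q(\psi)=\int\psi\cdot\nabla f\dd\sigma$, and \eqref{eq:green} gives the formula for $\mathfrak v$.

For $\mathfrak m$, write $\varrho\dv\psi=\frac1{4\pi}\Delta f-\varrho\,\psi\cdot\nabla\log\Delta Q$ in $S^\circ$. Apply \eqref{eq:green} with $\phi$ equal near $S$ to $\log\Delta Q$, and then to $\frac12\log(y^2+\eps)$. We may let $\eps\downarrow0$, because $\im\psi/y$ is bounded and $(\log|y|)^S$ is locally integrable. This turns the right-hand side in \eqref{eq:mv} into \eqref{eq:mean}.
\end{proof}

\section{Some estimates for the energy and the electric field}

\subsection{Resampling a part of the gas}

Fix a disc containing $S$ outside which $W\ge\max(1,c_0\log|z|)$ for some $c_0>0$. Fix a symmetric $\chi_0\in C_c^\infty$ with $0\le\chi_0\le1$ that equals $1$ on this disc. To control the weights near the axis we use
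$$\Lambda_n(z)=\chi_0(z)\log\Big(1+\frac1{y^2+n^{-1/4}}\Big).$$
Write $\omega(\delta)=\delta\log(2/\delta)$. Since $\sigma$ has bounded density, for every set $U$ with $\sigma(U)=\delta$ we have
\begin{equation}\label{eq:Lambda}
\int_U\big(|\log|y||+\Lambda_n\big)\dd\sigma\le C\omega(\delta).\qquad\text{Also,}\quad\|\Lambda_n\|_{5/4}\le\|\Lambda_n\|_2\le Cn^{1/4}.
\end{equation}

\begin{lemma}\label{lem:resample}
There are constants $p$ and $C$ with the following property. Let $K=K_n\subset S$ be symmetric Borel sets, possibly empty, whose distance to $\R$ is bounded below. Put $U=\C\setminus K$ and $\delta=\sigma(U)$, and let $\eps_n\to0$. Then for large $n$, on the event $\|\nu_K\|_{-5/4}\le\eps_n\sqrt n$,
$$\EE\Big[\exp\Big(\gamma\big(G(\nu_U)+2I(\nu_U,\nu_K)+\tfrac n2\mu(W)\big)-p\,\mu_U(\Lambda_n)\Big)\,\Big|\,\mu_K\Big]\le\e^{Cn\omega(\delta)}.$$
\end{lemma}

\begin{proof}
Note that $\delta$ is bounded below, since $S^\circ$ meets $\R$. Given $\mu_K$, the number of points in $U$ is $N=n\delta-\nu(K)=n\delta+o(\sqrt n)$. By \eqref{eq:split}, their conditional law is $Z^{-1}\e^{-\gamma\mathcal H}\dd\lambda_N$, restricted to configurations in $U$, where
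$$\mathcal H=G(\nu_U)+2I(\nu_U,\nu_K)+n\mu_U(W).$$
Thus the conditional expectation equals $Z'/Z$, with
$$Z'=\int\exp\big(-\tfrac{\gamma n}2\mu_U(W)-p\,\mu_U(\Lambda_n)\big)\dd\lambda_N.$$

We first bound $Z'$ from above. Let $h=\exp(-\frac{\gamma n}2W-p\Lambda_n)$. On the fixed disc, $h\le(y^2+n^{-1/4})^p$ outside a set of capacity zero. So by \eqref{eq:weights} we can choose $p$ such that, for large $n$,
$$B_1=a_n\int_\R h\dd x\le n^{-1/2},\qquad B_2=\int_\HH b_n(y)h\dd A\le C.$$
With $r=\sqrt N$ we obtain
\begin{equation}\label{eq:Zup}
Z'\le\sum_{k+2m=N}\frac{B_1^kB_2^m}{k!\,m!}\le r^{-N}\e^{B_1r+B_2r^2}\le\exp\big(-\tfrac12N\log N+CN\big).
\end{equation}

For a lower bound on $Z$ we use Jensen's inequality,
\begin{equation}\label{eq:jensen}
\log Z\ge-\gamma\,\EE'\mathcal H-\EE'\log\frac{{\rm d}\PP'}{{\rm d}\lambda_N},
\end{equation}
with a trial law $\PP'$ obtained by stratified sampling. Suppose first that $N=2m$, and let $\tau=\frac2\delta\sigma_{U\cap\HH}$. Lift $\tau$ to $[0,1]$ along a space-filling curve that is H\"older continuous with exponent $\frac12$, and cut $[0,1]$ into $m$ intervals of equal mass. This gives $m\tau=\tau_1+\dots+\tau_m$, where $\tau_j$ is a probability measure carried by a set of diameter $d_j$, and $\sum d_j^2\le C$. By concavity of the logarithm,
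$$\sum_jF(\tau_j+\tau_j^*)\ge-2\sum_j\log d_j-Cm\ge m\log m-Cm.$$
Under $\PP'$, choose $w_1,\dots,w_m$ independently with laws $\tau_1,\dots,\tau_m$, permute them at random, and add their conjugates. Then $\mu_U(W)=0$, and the mean of $\nu_U$ is $\bar\nu=(2m/\delta-n)\sigma_U$, where $2m/\delta-n=o(\sqrt n)$. Hence $F(\bar\nu)=o(n)$, and $I(\bar\nu,\nu_K)=o(n)$ by \eqref{eq:elliptic}. Independence and \eqref{eq:Lambda} give
$$\EE'F(\nu_U)=F(\bar\nu)-\sum_jF(\tau_j+\tau_j^*)+2m\int g(2y)\dd\tau\le-m\log m+Cn\omega(\delta).$$
Since $m\log(n/m)\le Cn\omega(\delta)$, it follows that $\EE'\mathcal H\le Cn\omega(\delta)$. Identifying $\tau$ with its density, we have ${\rm d}\PP'/{\rm d}\lambda_N\le\prod_jm\tau(w_j)/b_n(\im w_j)$. So by \eqref{eq:weights} and \eqref{eq:Lambda}, the last expectation in \eqref{eq:jensen} is at most $m\log m+Cn\omega(\delta)$.

If $N=2m+1$, then $a>0$, and we add one independent point, uniform on a fixed interval in $S^\circ\cap\R$. This changes the entropy by $O(\log n)$. It changes $\EE'\mathcal H$ by $o(n)$, because the point stays away from $K$.

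In both cases $\log Z\ge-\frac12N\log N-Cn\omega(\delta)$. Together with \eqref{eq:Zup} this proves the lemma.
\end{proof}

Put $\cG=G(\nu)+n\mu(W)$. By Lemma \ref{lem:onsager}, $\cG\ge n$.

\begin{corollary}\label{cor:apriori}
For every $s>0$ we have $\limsup_n\EE\,\e^{s\cG/n}<\infty$. There are $C_*$ and $R$ such that $\PP(\cG>C_*n)\le\e^{-n}$, and such that $\nu$ is supported in $\{|z|\le R\}$ whenever $\cG\le C_*n$. Finally, $\mu/n\to\sigma$ weakly in probability.
\end{corollary}

\begin{proof}
By \eqref{eq:sobolev} and \eqref{eq:Lambda},
$$p\,\mu(\Lambda_n)\le Cn+Cn^{1/4}G(\nu)^{1/2}\le Cn+\tfrac\gamma2G(\nu).$$
So Lemma \ref{lem:resample} with $K=\emptyset$ gives $\EE\,\e^{\gamma\cG/2}\le\e^{Cn}$. The two bounds follow from the inequalities of Jensen and Markov. Choose $R$ so that the disc contains $\{W\le C_*\}$. The last claim follows from \eqref{eq:sobolev}.
\end{proof}

\subsection{A smooth change of variables}

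\begin{lemma}\label{lem:transport}
Let $\psi$ be admissible and $t\in\R$. There are random variables $Y_n$ with $|Y_n|\le C\cG/n$ such that
\begin{equation}\label{eq:ward}
\EE\exp\big(t\nu(\Xi\psi)+Y_n\big)=1
\end{equation}
and, in probability,
\begin{equation}\label{eq:Y}
Y_n-\frac tnA_\psi(\nu)\to-\frac t{2\gamma}\int\Big(\dv\psi+\alpha\frac{\im\psi}y\Big)\dd\sigma-\frac{t^2}{2\gamma}q(\psi).
\end{equation}
In particular, $\limsup_n\EE\,\e^{t\nu(\Xi\psi)}<\infty$ for every $t$.
\end{lemma}

\begin{proof}
Let $s=-t/(\gamma n)$ and $\Phi=\id+s\psi$. For large $n$ this is a bi-Lipschitz homeomorphism that commutes with conjugation and preserves $\R$ and $\HH$. Applying it to all points gives $\EE[\e^{-\gamma(H\circ\Phi-H)}J]=1$, where $J$ is the Jacobian with respect to $\lambda_n$.

By Taylor's formula, $H\circ\Phi-H=sH_1+\frac12s^2H_2+O(1/n)$, with
$$H_1=A_\psi(\mu)+n\mu(\psi\cdot\nabla Q),\qquad H_2=\re\iint_{z\ne w}[\psi]^2\dd\mu\dd\mu+n\mu\big(\nabla^2Q(\psi,\psi)\big).$$
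Insert $\mu=\nu+n\sigma$ in $H_1$. The term of order $n^2$ is $n^2\sigma(\psi\cdot\nabla W)=0$, so $H_1=n\nu(\Xi\psi)+A_\psi(\nu)$. The variable $H_2/n^2$ is bounded, and it tends to $q(\psi)$ in probability because $\mu/n\to\sigma$.

Each real point contributes $O(1/n)$ to $\log J$, and $k/n\to0$ in probability since $\sigma(\R)=0$. A point $w\in\HH$ with imaginary part $y$ contributes
$$s\dv\psi(w)+O(s^2)+\int_0^{\log(1+s\im\psi(w)/y)}\kappa(\sqrt n\,y\,\e^r)\dd r.$$
The integral is always $O(|s|)$. It equals $s(\alpha\im\psi(w)/y+o(1))$ uniformly for $y\ge\eps$, for each $\eps>0$. Thus $\log J$ is bounded, and it converges in probability to the first term on the right of \eqref{eq:Y}. (The factor $\frac12$ arises because we sum over $\HH$ only.) This proves \eqref{eq:ward} and \eqref{eq:Y}. The bound on $Y_n$ follows from Lemma \ref{lem:comm}.

Finally, $\EE\,\e^{t\nu(\Xi\psi)/2}\le(\EE\,\e^{-Y_n})^{1/2}$ by \eqref{eq:ward} and the Cauchy--Schwarz inequality. This is bounded by Corollary \ref{cor:apriori}.
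\end{proof}

Let $c=\cC\nu$ be the complex electric field. On the event $\cG\le C_*n$, \eqref{eq:elliptic} and \eqref{eq:sobolev} give, for each $\chi\in C_c^\infty(\C)$,
\begin{equation}\label{eq:cbound}
\|\nu\|_{-5/4}+\|\chi c\|_{-1/8}\le C_\chi\sqrt n.
\end{equation}
Inside the droplet, and in a slightly weaker norm, the field is smaller.

\begin{lemma}\label{lem:small}
For $\theta\in C_c^\infty(S^\circ)$ we have $\EE\big[1_{\{\cG\le C_*n\}}\|\theta c\|_{-1/4}^2\big]=o(n)$.
\end{lemma}

\begin{proof}
For admissible $\psi\in C_c^\infty(S^\circ)$, \eqref{eq:Xi} gives $\nu(\Xi\psi)=-2\re\int\psi c\dd\sigma$, and this is tight by Lemma \ref{lem:transport}. Since $c(\bar z)=\overline{c(z)}$, the right-hand side does not change when an arbitrary $\psi\in C_c^\infty(S^\circ)$ is symmetrized. Using both $\psi$ and $\ii\psi$, we conclude that $\widehat{\theta c}(\xi)$ is tight for each $\xi$.

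On the event $\cG\le C_*n$, \eqref{eq:cbound} shows that $|\widehat{\theta c}(\xi)|^2/n$ is bounded uniformly for $|\xi|\le T$. By dominated convergence, these frequencies contribute $o(n)$ to the expectation. Again by \eqref{eq:cbound}, the frequencies $|\xi|>T$ contribute at most $CT^{-1/4}n$. Now let $T\to\infty$.
\end{proof}

\subsection{Cutting the gas along ellipses}

The next lemma says that, for a well chosen ellipse, the charges inside and outside interact only at order $o(n)$. The choice is made by averaging over translations, as in Kendall's treatment of the lattice point problem \cite{Ke}. By an ellipse we mean the open region that it bounds.

\begin{lemma}\label{lem:cut}
Let finitely many ellipses with disjoint closures in $S^\circ\cap\HH$ be given. Let $\eps>0$ be so small that this property survives any translations of length at most $\eps$. Then there are such translations, deterministic but depending on $n$, and events $\cA_n\subset\{\cG\le C_*n\}$ with $\PP(\cA_n)\to1$, for which the following holds.

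Let $\cE$ consist of the translated ellipses and their mirror images. Let $K$ be their union and $U=\C\setminus K$. Then, uniformly on $\cA_n$ and with $C'$ depending on the given ellipses:
\begin{itemize}
\item[\rm(a)] $\|\nu_E\|_{-5/4}=o(\sqrt n)$ for $E\in\cE$.
\item[\rm(b)] If $\rho$ and $\rho'$ are finite signed measures on distinct $E,E'\in\cE$, then
$$|I(\rho,\nu-\nu_E)|\le C'\sqrt n\,\|\rho\|_{-5/4},\qquad|I(\rho,\rho')|\le C'\|\rho\|_{-5/4}\|\rho'\|_{-5/4}.$$
\item[\rm(c)] $I(\nu_U,\nu_K)=o(n)$ and $G(\nu)=G(\nu_U)+\sum_{E\in\cE}G(\nu_E)+o(n)$.
\item[\rm(d)] $A_\psi(\nu)=A_\psi(\nu_U)+\sum_{E\in\cE}A_\psi(\nu_E)+o(n)$ for every admissible $\psi$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $\theta\in C_c^\infty(S^\circ)$ equal to $1$ near all the allowed translates and their mirror images. For an ellipse $E$, the distribution $\bar\partial1_E$ is a measure on $\partial E$. Its Fourier transform is $O(\langle\xi\rangle^{-1/2})$, by the asymptotics of the Bessel function $J_1$. Let $T_E=\theta c\,\bar\partial1_E$. Plancherel's theorem in the translation variable $\zeta$ gives
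\begin{align*}
\int_\C\|T_{E+\zeta}\|_{-3/4}^2\dd A(\zeta)
&=\frac1{(2\pi)^2}\iint|\widehat{\theta c}(\eta)|^2\,|\widehat{\bar\partial1_E}(\xi-\eta)|^2\langle\xi\rangle^{-3/2}\dd\xi\dd\eta\\
&\le C'\|\theta c\|_{-1/4}^2,
\end{align*}
because $\int\langle\xi-\eta\rangle^{-1}\langle\xi\rangle^{-3/2}\dd\xi\le C\langle\eta\rangle^{-1/2}$. By Lemma \ref{lem:small} and Fubini's theorem, we can choose the translations so that $\EE[1_{\{\cG\le C_*n\}}\|T_E\|^2_{-3/4}]=o(n)$ for each translated ellipse. By symmetry the same holds for the mirror images. Let $\cA_n$ be the event that $\cG\le C_*n$, that no point lies on any $\partial E$, and that
$$\|\theta c\|_{-1/4}+\sum_{E\in\cE}\|T_E\|_{-3/4}\le\eps_n\sqrt n.$$
If $\eps_n\to0$ slowly enough, then $\PP(\cA_n)\to1$. We work on $\cA_n$ from now on.

Near $\partial E$ the function $c$ is continuous and belongs to $H^1$, so
$$\bar\partial(1_Ec)=\pi\nu_E+T_E.$$
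This gives (a), since $1_E$ is a multiplier of $H^{-1/4}$. By Liouville's theorem and \eqref{eq:elliptic}, it also gives
\begin{equation}\label{eq:cut}
\cC\nu_E=1_Ec+r_E,\qquad\cC(\nu-\nu_E)=(1-1_E)c-r_E,\qquad\|\chi r_E\|_{1/4}=o(\sqrt n),
\end{equation}
where $r_E=-\frac1\pi\cC T_E$ and $\chi\in C_c^\infty(\C)$ is arbitrary.

For (b), let $h=g*(\nu-\nu_E)$. Then $\|h\|_{L^2(E)}\le C\sqrt n$ by \eqref{eq:elliptic}, \eqref{eq:cbound} and (a). By \eqref{eq:cut}, $2\partial h=r_E$ in $E$. As $h$ is real, $h|_E$ has a continuous extension with $H^{5/4}$ norm at most $C'\sqrt n$. This proves the first inequality. The second holds because $g(z-w)$ is smooth near the closure of $E\times E'$.

For (c) and (d) we use the identity, valid for any symmetric bilinear form $\mathcal B$,
$$\mathcal B(\nu,\nu)-\mathcal B(\nu_U,\nu_U)-\sum_E\mathcal B(\nu_E,\nu_E)=2\sum_E\mathcal B(\nu_E,\nu-\nu_E)-\sum_{E\ne E'}\mathcal B(\nu_E,\nu_{E'}).$$
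For $\mathcal B=I$, every term on the right is $o(n)$ by (a) and (b), and $I(\nu_U,\nu_K)$ is a linear combination of the same terms. The masses $\nu(E)$ and $\nu(U)$ are $o(\sqrt n)$ by (a). This proves (c).

Now let $\mathcal B$ have the kernel $[\psi]$. The terms with $E\ne E'$ are $o(n)$, again because the kernel is smooth there. For the other terms we use the Cauchy--Pompeiu formula in the form
$$[\psi](z,w)=-\frac1\pi\int\frac{\bar\partial\psi(\zeta)}{(\zeta-z)(\zeta-w)}\dd A(\zeta).$$
The integral of the absolute value is $O(1+|\log|z-w||)$, and $\nu_E$ and $\nu-\nu_E$ have no common atom. So Fubini's theorem and \eqref{eq:cut} give
$$\mathcal B(\nu_E,\nu-\nu_E)=-\frac1\pi\int\bar\partial\psi\,\big((1-2\cdot1_E)\,r_E\,c-r_E^2\big)\dd A.$$
The function $(1-2\cdot1_E)\bar\partial\psi$ is a multiplier of $H^{1/4}$. Since $c\in L^{8/5}_{\rm loc}$, the integral agrees with the duality between $H^{1/4}$ and $H^{-1/4}$. Taking $\chi=1$ on the support of $\psi$, we bound it by
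$$C'\|\chi r_E\|_{1/4}\big(\|\chi c\|_{-1/4}+\|\chi r_E\|_{1/4}\big),$$
which is $o(n)$ by \eqref{eq:cbound} and \eqref{eq:cut}. This proves (d).
\end{proof}

\section{Proof of Theorems \ref{th:stress} and \ref{th:main}}

\begin{proof}[Proof of Theorem \ref{th:stress}]
Fix $0<\delta<\frac12$. In this proof, constants $C$ do not depend on $\delta$ or on the ellipses. Constants $C'$ and the terms $o(n)$ may depend on them.

\medskip\noindent\emph{Step 1: Choice of the ellipses.}
Let $\Omega=2\|\bar\partial\psi\|_\infty+1$. For $z_0\in S^\circ\cap\HH$ consider the linear vector field
$$V_{z_0}(z)=\bar\partial\psi(z_0)\,\bar z+\ii\Omega z.$$
It has the same shear as $\psi$ at $z_0$. It equals $\ii\bar\partial$ applied to the quadratic form $\Omega|z|^2+\im(\bar\partial\psi(z_0)\bar z^2)$, which lies between $\frac12\Omega|z|^2$ and $\frac32\Omega|z|^2$. Hence $V_{z_0}$ is divergence free, and its orbits bound ellipses of uniformly bounded eccentricity.

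Place ellipses of this shape around each $z_0$. By Vitali's covering theorem we can select finitely many of them, of diameter at most $\delta$ and with disjoint closures in $S^\circ\cap\HH$, which together with their mirror images have $\sigma$-measure greater than $1-\delta$. Apply Lemma \ref{lem:cut}, with $\eps$ so small that $\sigma(U)\le\delta$ and that each translated ellipse still contains its point $z_0$. By Lemma \ref{lem:onsager} and Lemma \ref{lem:cut}(c), on $\cA_n$ we have
\begin{equation}\label{eq:sumG}
G(\nu_E)\ge0,\qquad\sum_{E\in\cE}G(\nu_E)\le C_*n+o(n).
\end{equation}

\medskip\noindent\emph{Step 2: The complement holds little energy.}
On $\cA_n$ we have $\|\nu_K\|_{-5/4}=o(\sqrt n)$ and $I(\nu_U,\nu_K)=o(n)$. By \eqref{eq:Lambda} and \eqref{eq:cbound}, we also have $\mu_U(\Lambda_n)\le Cn\omega(\delta)+O(n^{3/4})$ there. So Lemma \ref{lem:resample} and Markov's inequality show that, with probability tending to one,
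\begin{equation}\label{eq:rest}
G(\nu_U)+n\mu(W)\le Cn\omega(\delta).
\end{equation}
As $\delta$ is arbitrary, this already proves that $\mu(W)\to0$.

\medskip\noindent\emph{Step 3: Sliding along an ellipse.}
Let $E\in\cE$ lie in $\HH$, and let $z_1$ be its center. Put
$$v(z)=\frac{\varrho(z_0)}{\varrho(z)}\,V_{z_0}(z-z_1).$$
This field is tangent to $\partial E$ and satisfies $\dv(\varrho v)=0$. Its flow $\varphi_t$ therefore preserves $E$ and $\sigma_E$. We claim that
\begin{equation}\label{eq:slip}
A_v(\nu_E)/n\to0\quad\text{in probability.}
\end{equation}

Fix a small $t\ne0$. Let $\Phi$ be the map equal to $\varphi_t$ on $E$, to its mirror image on $E^*$, and to the identity elsewhere. It acts bijectively on configurations, leaves $\mu(W)$ unchanged, and replaces $\nu$ by $\Phi_*\nu$. If $J$ is its Jacobian with respect to $\lambda_n$, then \eqref{eq:split} gives
\begin{equation}\label{eq:slipward}
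\EE\big[\e^{-\gamma(F(\Phi_*\nu)-F(\nu))}J\big]=1.
\end{equation}

We evaluate the integrand on $\cA_n$. Let $h_n=\log(b_n(y)/\varrho)$. Since $\varphi_t$ preserves $\sigma_E$,
$$\log J=\mu_E(h_n\circ\varphi_t-h_n)=\nu_E(h_n\circ\varphi_t-h_n).$$
The functions $h_n$ converge uniformly near $E$ to the smooth function $\log(y^\alpha/\varrho)$, and the total variation of $\nu_E$ is at most $2n$. Hence $\log J=o(n)$ by Lemma \ref{lem:cut}(a).

Next, split both $\nu$ and $\Phi_*\nu$ into their parts on $E$, on $E^*$, and on the rest of the plane. The parts on $E$ and $E^*$ have $H^{-5/4}$ norm $o(\sqrt n)$, and the third part is the same for both measures. By Lemma \ref{lem:cut}(b), all interactions between different parts are $o(n)$. Therefore
\begin{align*}
F(\Phi_*\nu)-F(\nu)&=2\big(F((\varphi_t)_*\nu_E)-F(\nu_E)\big)+o(n)\\
&\le2tA_v(\nu_E)+C't^2n+o(n).
\end{align*}
In the last step we used Lemma \ref{lem:comm}, \eqref{eq:sumG}, and the expansion $\varphi_t=\id+tv+O(t^2)$ in $C^1(E)$. Inserting these estimates into \eqref{eq:slipward}, we find for every $\eta>0$
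$$\PP\big(\cA_n\cap\{-\operatorname{sgn}(t)A_v(\nu_E)>\eta n\}\big)\le\exp\big(-\gamma(2|t|\eta-C't^2)n+o(n)\big).$$
Choosing $|t|$ small, with either sign, proves \eqref{eq:slip}.

\medskip\noindent\emph{Step 4: Conclusion.}
Let $E$ be as in Step 3 and put $\zeta=\partial\psi(z_0)-\ii\Omega$. On the convex set $E$, the field $\psi(z)-v(z)-\zeta z$ has Lipschitz constant at most $C\delta$. For the field $\zeta z$ the kernel is constant, so on $\cA_n$
$$A_{\zeta z}(\nu_E)=\re\zeta\,\big(\mu(E)-\nu(E)^2\big)=\tfrac n2\dv\psi(z_0)\,\sigma(E)+o(n).$$
By Lemma \ref{lem:comm},
$$\Big|A_\psi(\nu_E)-\frac n2\int_E\dv\psi\dd\sigma\Big|\le|A_v(\nu_E)|+C\delta\big(G(\nu_E)+n\sigma(E)\big)+o(n).$$
By symmetry, the left-hand side has the same value for $E^*$. The same lemma gives $|A_\psi(\nu_U)|\le CG(\nu_U)$. Now add up, using Lemma \ref{lem:cut}(d), \eqref{eq:sumG}, \eqref{eq:rest} and \eqref{eq:slip}. With probability tending to one,
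$$\Big|\frac1nA_\psi(\nu)-\frac12\int\dv\psi\dd\sigma\Big|\le C\omega(\delta).$$
Letting $\delta\downarrow0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take $\psi$ and $f_0$ from Lemma \ref{lem:field}. Then $X_f^{(n)}=\nu(\Xi\psi)+\mu(f_0)$ and $|\mu(f_0)|\le C\mu(W)\le C\cG/n$. Put $\tilde Y_n=Y_n-t\mu(f_0)$, with $Y_n$ as in Lemma \ref{lem:transport}. Then
$$\EE\exp\big(tX_f^{(n)}+\tilde Y_n\big)=1,\qquad|\tilde Y_n|\le C\cG/n.$$
As at the end of the proof of Lemma \ref{lem:transport}, this implies that all exponential moments of $X_f^{(n)}$ stay bounded. By \eqref{eq:Y}, Theorem \ref{th:stress} and \eqref{eq:mv},
$$\tilde Y_n\to-\ell\quad\text{in probability},\qquad\text{where }\ell=t\,\mathfrak m(f)+\tfrac12t^2\,\mathfrak v(f).$$
Corollary \ref{cor:apriori} provides uniform integrability, so $\e^{\tilde Y_n+\ell}\to1$ in $L^2$. By the Cauchy--Schwarz inequality,
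$$\EE\,\e^{tX_f^{(n)}}-\e^\ell=\EE\Big[\e^{tX_f^{(n)}}\big(1-\e^{\tilde Y_n+\ell}\big)\Big]\to0.\qedhere$$
\end{proof}

\section{Examples}

\subsection{Real matrix models}

Let $V$ be a polynomial with real coefficients, let $x_0\in\R$ and $L\ge0$, and let $\Sigma\subset\C$ be closed and symmetric. On real $n\times n$ matrices $X$ with spectrum in $\Sigma$, consider the density proportional to
\begin{equation}\label{eq:matrix}
|\det(X-x_0)|^{Ln}\exp\Big(-\frac n2\Tr XX^T-n\Tr V(X)\Big).
\end{equation}
Its ratio to the Ginibre density depends only on the eigenvalues. Hence the eigenvalues have the law \eqref{eq:model} with \eqref{eq:ginoe} and
$$Q(z)=|z|^2+2\re V(z)-2L\log|z-x_0|\ \text{ on }\Sigma,\qquad Q=\infty\ \text{ elsewhere}.$$
The cutoff $\Sigma$ is needed when $\deg V\ge3$. Corollary \ref{cor:real} applies in the bulk whenever (A2) holds, and up to the edge whenever $Q$ is regular. Here $\Delta Q=4$ on $S$, so the limiting mean is $\frac1{8\pi}\int\Delta f\,[1_S+2(\log|y|)^S]\dd A$.

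\begin{example}
For $V=0$, $x_0=0$, $L>0$ and $\Sigma=\C$ we obtain the induced real Ginibre ensemble. The droplet is the annulus $L\le|z|^2\le L+1$, and $Q$ is regular. If $f_{1,l}$ and $f_{2,l}$ are the Fourier coefficients of $f$ on the two boundary circles, then
$$\mathfrak v(f)=\frac1{2\pi}\int_S|\nabla f|^2\dd A+\sum_{l\in\mathbb Z}|l|\big(|f_{1,l}|^2+|f_{2,l}|^2\big).$$
\end{example}

\begin{example}
For $V(z)=-\tau z^2/2$ with $|\tau|<1$, $L=0$ and $\Sigma=\C$ we obtain the real elliptic ensemble, for which $Q$ is again regular. As a check, take $\tau=0$ and $f=\re z^2$ near the unit disc. Then $\psi(z)=\bar z$ on $S$, and \eqref{eq:mv} and \eqref{eq:var} give $\mathfrak m(f)=1$ and $\mathfrak v(f)=2$. These are the mean and the variance of $\Tr X^2$.
\end{example}

\subsection{The plasma at a Neumann wall}

Let $a=0$, $n=2m$ and $b(y)=y^\alpha$ with $\alpha>-1$. Then \eqref{eq:model} is the law on $\HH^m$ with density proportional to
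$$\prod_{i<j}|w_i-w_j|^\beta|w_i-\bar w_j|^\beta\prod_j(\im w_j)^{\alpha+\beta/2}\,\e^{-\beta mQ(w_j)}.$$
For $\alpha=0$ this is the one-component plasma at a Neumann wall \cite{F}. For $\alpha=\beta/2$ it is the gas in \cite[(1.2)]{BKS}. Theorem \ref{th:main} applies to both for every $\beta>0$.

Here too there is an exact check. If $Q(z)=|z|^2$, then by homogeneity $\gamma n\sum_i|z_i|^2$ has a Gamma distribution with shape parameter $\beta n(n-1)/8+(2+\alpha)n/4$. Therefore
$$\sum_{i=1}^n|z_i|^2-\frac n2\to N\Big(\frac{2+\alpha}\beta-\frac12,\ \frac2\beta\Big).$$
This agrees with \eqref{eq:mv}, where now $\psi(z)=z/2$ on $S$.

\end{document}
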